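\documentclass{amsart}
\usepackage{amssymb,amsmath}
\DeclareMathOperator{\spn}{Span}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
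\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{conj}{Conjecture (CT)}

\begin{document}

\title[Mordell--Weil in Low Dimension]{A Conditional Mordell--Weil Theorem for Cubic Surfaces and Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{cubic surfaces, rational points, Mordell--Weil problem, $R$-equivalence}
\subjclass[2020]{Primary 14G05, Secondary 14G12, 14J26, 14M22}

\begin{abstract}
Let $X$ be a smooth cubic hypersurface of dimension $n\ge 2$ over a number field $k$. Manin asked for a finite description of $X(k)$ in the spirit of the Mordell--Weil theorem. For surfaces even the weak form of this problem, the finiteness of $R$-equivalence, is open. We show that Colliot-Th\'el\`ene's conjecture on the Brauer--Manin obstruction implies that $X(k)$ is covered by finitely many rational parametrizations, so that $X(k)/R$ is finite. For $n\ge5$ it also implies that $X(k)$ is finitely generated by secants and tangents. The main step is unconditional: if $X$ has a rational point, then it is the base of a rationally connected fibration that factors through an affine space. The proof uses a construction of Alexeev and Schreieder, a theorem of Bloch and Colliot-Th\'el\`ene on zero-cycles, and the invariant theory of webs of quadrics.
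\end{abstract}
\maketitle

\section{Introduction}

Let $k$ be a number field and $X\subset\PP^{n+1}$ a smooth cubic hypersurface over $k$. For $\cS\subseteq X(k)$, let $\spn(\cS)$ be the smallest subset of $X(k)$ that contains $\cS$, and contains $R$ whenever it contains $P$ and $Q$ and $\ell\cdot X=P+Q+R$ for a $k$-line $\ell\not\subset X$. The Mordell--Weil problem of Manin \cite{Ma} is to decide whether $X(k)=\spn(\cS)$ for a finite set $\cS$. Over $\Q$ this was proved for $n\ge48$ by Papanikolopoulos and Siksek \cite{PS}, and for $n\ge29$ by Brandes and Dietmann \cite{BD}. It also holds for surfaces with two skew rational lines \cite{Si}.

The central case is $n=2$. Here one does not know the analogue of the weak Mordell--Weil theorem, which is the finiteness of the set $X(k)/R$ of points modulo chains of rational curves. Colliot-Th\'el\`ene and Sansuc \cite[\S2.8]{CTS87} showed that if the universal torsors with a rational point are stably rational, then finitely many rational parametrizations give all of $X(k)$. Tschinkel and Zhang \cite{TZ} recently verified this hypothesis for quartic del Pezzo surfaces, and so for cubic surfaces with a rational line. It is open for cubic surfaces in general. Scavia, Tschinkel and Zhang \cite{STZ} have shown that it can fail for del Pezzo surfaces of degree $2$ over $\Q(t)$, and that a geometrically rational surface over $\Q(s,t)$ can have infinitely many $R$-equivalence classes.

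We obtain the finite parametrization from the standard conjecture on the \emph{existence} of rational points \cite{CT03}.

\begin{conj}
If $V$ is a smooth projective rationally connected variety over $k$, then $V(k)$ is dense in the Brauer--Manin set $V(\mathbf{A}_k)^{\Br}$.
\end{conj}

\begin{thm}\label{thm:main}
Assume \textup{(CT)}, and let $n\ge2$. There are finitely many rational maps $\varphi_j:\A^N\dashrightarrow X$ over $k$ such that every point of $X(k)$ is the value of some $\varphi_j$ at a $k$-point of its domain. In particular $X(k)/R$ is finite.
\end{thm}

\begin{thm}\label{thm:span}
Assume \textup{(CT)}, and let $n\ge5$. Then $X(k)=\spn(\cS)$ for a finite set $\cS$.
\end{thm}

As far as we know, the finiteness of $X(k)/R$ for cubic surfaces had not been deduced from any of the usual arithmetic conjectures. We have not been able to remove (CT), and we do not settle the question about $\spn$ for $2\le n\le4$. The geometric result behind Theorem~\ref{thm:main} needs no hypothesis.

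\begin{thm}\label{thm:geom}
Let $X$ be a smooth cubic hypersurface of dimension $n\ge2$ over a field $K$ of characteristic $0$, with $X(K)\ne\emptyset$. There are a smooth projective variety $Y$ with $Y(K)\neq\emptyset$, a dense open $Y^\circ\subseteq Y$, and a dominant morphism $f:Y^\circ\to X$ such that
\begin{enumerate}
\item[(i)] the generic fibre of $f$ is rationally connected;
\item[(ii)] $f$ factors through an open subset of an affine space over $K$.
\end{enumerate}
\end{thm}

\subsection{Notation}
All fields have characteristic $0$, and $k$ is always a number field. A variety is \emph{rationally connected} if it is geometrically integral and a smooth projective model is geometrically rationally connected. The letter $S$ denotes a smooth cubic surface $F=0$, with hyperplane class $H$, and
\[
h(a):=h^0(S,\cO(a))=1+3a(a+1)/2 .
\]
Let $\cG\subset X\times X$ be the open set of pairs $(x,w)$ spanning a line that meets $X$ in three distinct points. We call the third point $x\circ w$. For every $x$, the map $w\mapsto x\circ w$ is an involution of a dense open subset of $X$.

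\subsection{A sketch of the proof of Theorem~\ref{thm:main}}
In proving the Cassels--Swinnerton-Dyer conjecture for surfaces, Alexeev and Schreieder \cite{AS} construct a point of $S$ from four points and a choice of tangent directions. In Section~\ref{sec:octad} we view this as a map $\psi:\cP\dashrightarrow S$, where $\cP$ is a $\PP^1$-bundle over the space of quadruples. In Sections~\ref{sec:webs} and~\ref{sec:fibres} we show that the general fibre of $\psi$ is birational to a Fano sevenfold, which parametrizes certain webs of quadrics in $\PP^4$. In Section~\ref{sec:lift} we show that a generic quadruple in a fixed rational equivalence class belongs to a family parametrized by an affine space. Together these give Theorem~\ref{thm:geom}.

Now consider chains $x,\ x\circ f(y_1),\ (x\circ f(y_1))\circ f(y_2),\dots$. Those of length four that join two given points form a rationally connected variety. In Section~\ref{sec:MW} we show that, among sufficiently many suitably chosen points of $X(k)$, there are two for which this variety has no Brauer--Manin obstruction. By (CT) these two are joined by a rational chain, and the theorem follows.

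\section{Some results on rationally connected varieties}

\subsection{Rational connectedness}
Over an algebraically closed field, a smooth projective rationally connected variety is simply connected, its Picard group is a lattice, and its Brauer group is finite. We use without comment the theorem of Graber, Harris and Starr \cite{GHS}: a fibration with rationally connected base and generic fibre has rationally connected total space. We also use that a smooth cubic hypersurface of dimension at least $2$ with a rational point is unirational \cite{Ko}, so that its rational points are Zariski dense.

\begin{thm}[Braun--Greb--Langlois--Moraga, Zhang]\label{thm:fano}
Over an algebraically closed field, let $M$ be a projective variety which is a good quotient of a smooth variety by a reductive group. If a multiple of $-K_M$ is an ample Cartier divisor, then $M$ is rationally connected.
\end{thm}

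Indeed $M$ is of klt type by \cite{BGLM}, hence klt, and klt Fano varieties are rationally connected by \cite{Zh}.

\subsection{Zero-cycles}
Let $S$ be defined over $K$, with $S(K)\ne\emptyset$. Let $T$ be the torus with character group $\Pic\overline S$, and let $\cT\to S$ be a universal torsor. For a field $L\supseteq K$, sending a closed point $p\in S_L$ to the corestriction of the class of $\cT_p$ defines a homomorphism $\mathrm{CH}_0(S_L)\to H^1(L,T)$.

\begin{thm}[Bloch, Colliot-Th\'el\`ene, Sansuc]\label{thm:chow}
This homomorphism is injective on classes of degree $0$.
\end{thm}

By \cite{Bl,CTS81} the kernel is a quotient of $H^1(L,K_2\overline L(S)/K_2\overline L)$. This group vanishes in the presence of a rational point \cite{CT83}.

\subsection{Brauer groups in families}
Part (ii) of the next lemma is a version of Harari's specialization theorem \cite{Ha} (see also \cite[\S4]{HW}). We need the thin set to be independent of the curve.

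\begin{lem}\label{lem:brauer}
Let $\pi:V\to\Omega$ be a smooth projective morphism with rationally connected fibres, over a smooth integral $k$-variety.
\begin{enumerate}
\item[(i)] The order of $\Br V_K/\Br K$ is bounded, over all fields $K$ and all points of $\Omega(K)$.
\item[(ii)] There is a thin set $\Theta\subset\Omega(k)$ with the following property. If $C\to\Omega$ is a morphism from a smooth curve, taking $c\in C(k)$ to $\omega\notin\Theta$, then $\Br V_{\cO_{C,c}}\to\Br V_\omega$ is surjective.
\item[(iii)] Let $K=k(C)$, where $C$ is a smooth curve with a $k$-point. If $V_1/k$ and $V_2/K$ are smooth, projective and rationally connected, then $\Br(V_1\times_kV_2)$ is generated by $\Br V_1$ and $\Br V_2$.
\end{enumerate}
\end{lem}
\begin{proof}
We first recall why $H^3(k(C),\Gm)=0$. Take $C$ projective, with Jacobian $J$. By Tsen's theorem the group is $H^3(k,\overline k(C)^*)$. By class field theory $H^3(k,\overline k^*)=H^3(k,\Div\overline C)=0$. So we need $H^2(k,\Div\overline C)$ to surject onto $H^2(k,\Pic\overline C)=H^2(k,\Z)\oplus H^2(k,J)$. The rational point accounts for the first summand. The second is the sum over the real places of the groups $J(k_v)/\text{norms}$ \cite[I.6]{Mi}, which are generated by differences of real points. Each generator is obtained from a closed point $p$ and a quadratic character of $k(p)$ that is non-trivial at exactly one real place.

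Let $P=R^1\pi_*\Gm$ and $B=R^2\pi_*\Gm$. These are local systems with finite monodromy, of lattices and of finite groups. For a regular connected $\Omega$-scheme $Z$, let $\cB(Z)=H^2(Z,\tau_{[1,2]}R\pi_*\Gm)$. There are exact sequences
\begin{gather*}
\Br Z\to\Br V_Z\to\cB(Z)\to H^3(Z,\Gm),\\
0\to H^1(Z,P)\to\cB(Z)\to H^0(Z,B)\to H^2(Z,P)=H^1(Z,P\otimes\Q/\Z).
\end{gather*}
Part (i) follows.

For (ii), choose a finite \'etale Galois cover of $\Omega$ that trivializes $P$, $B$ and the image of $H^0(\Omega,B)$ in $H^1(\Omega,P\otimes\Q/\Z)$. Let $\Theta$ be the set of points with disconnected fibre. Inflation is injective on $H^1$, so $\cB(\Omega)\to\cB(\omega)$ is bijective for $\omega\notin\Theta$. Thus a class in $\Br V_\omega$ extends to some $b\in\cB(\cO_{C,c})$, and over $k(C)$ this comes from some $\beta\in\Br V_{k(C)}$. The residue of $\beta$ along $V_\omega$ is constant, as $V_\omega$ is geometrically simply connected. We remove it by subtracting a class in $\Br k(C)$. Since $\cB(\cO_{C,c})\to\cB(k(C))$ is injective, $\beta$ now specializes to the given class modulo $\Br k$.

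For (iii), the geometric Picard and Brauer groups are additive on products of rationally connected varieties, and hence so is $\cB(K)$. For $V_1$ we have $\cB(k)=\cB(K)$, again by injectivity of inflation.
\end{proof}

\section{Four Tangent Vectors}\label{sec:octad}

The construction in this section is that of \cite[\S4]{AS}; we need some dimension counts for it. It is defined over the ground field of $S$, but our claims are geometric. So we assume until the end of Section~\ref{sec:fibres} that $K$ is algebraically closed.

Let $\cH$ be the variety of non-coplanar quadruples $Z=\{z_1,\dots,z_4\}\subset S$. Given $Z$, take the $z_i$ as coordinate vectors and put $\gamma_{ij}=\nabla F(z_i)\cdot z_j$. Let $A_Z\subseteq\bigwedge^2K^4$ be the space of skew matrices $a$ with
\[
\textstyle\sum_j a_{ij}\gamma_{ij}=0\qquad(1\le i\le4).
\]
If no row of $a$ vanishes, then its $i$-th row is a tangent direction to $S$ at $z_i$, and we get a subscheme $\xi(Z,a)\subset S$ of length $8$. The quadrics containing it are the $\sum_{i<j}b_{ij}x_ix_j$ with
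\begin{equation}\label{eqn:quadrics}
\textstyle\sum_ja_{ij}b_{ij}=0\qquad(1\le i\le4),
\end{equation}
where $b_{ji}=b_{ij}$. These four conditions have sum zero.

\begin{lem}\label{lem:jump}
The open set $\cH_0=\{Z:\dim A_Z=2\}$ is dense. The schemes $\xi(Z,a)$ with $Z\notin\cH_0$ form a family of dimension at most $8$.
\end{lem}
\begin{proof}
We have $\dim A_Z=2+r$, where $r$ is the dimension of the space of $\lambda\in K^4$ with $\lambda_i\gamma_{ij}=\lambda_j\gamma_{ji}$ for all $i,j$. Write $z\to z'$ if $z'\in T_zS$. Note that $\lambda_i=0\ne\lambda_j$ implies $z_j\to z_i$.

Suppose $r\ge2$. Then for every $i$ there is $j\ne i$ with $z_j\to z_i$. Choose one such arrow for each $i$. A point not on a cycle of arrows contributes at most one parameter. A cycle of length $m$ contributes at most $m$. For $m=2$ this is because both points lie on one of the $27$ lines. For $m\ge3$ it is because, for general $z_1$, the curve $\{z:z\to z_1\}$ is an irreducible sextic, and so is contained in no plane. Thus $Z$ depends on at most $4$ parameters, and the tangent directions on at most $4$ more.

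For $r=1$ it suffices to show that $Z$ depends on at most $6$ parameters. This is clear if $\lambda$ has a zero entry, since then either one point has two outgoing arrows or one point has three incoming arrows. Otherwise $z_3$ and $z_4$ lie on the cubic
\[
G(z)=\gamma_{12}T_2(z)Q_1(z)-\gamma_{21}T_1(z)Q_2(z),
\]
where $T_i(z)=\nabla F(z_i)\cdot z$ and $Q_i(z)=\nabla F(z)\cdot z_i$. This gives the bound unless $G=cF$ for some $c\in K$. If $c\ne0$ then $T_1=T_2=0$ is a line of $S$. If $c=0$ then either $\gamma_{12}=\gamma_{21}=0$, or $T_i\mid Q_i$ for $i=1,2$. In all these cases both $z_1$ and $z_2$ lie on lines of $S$, and the bound holds again.
\end{proof}

Let $\cP\to\cH_0$ be the $\PP^1$-bundle with fibres $\PP(A_Z)$. It is irreducible of dimension $9$.

\begin{lem}\label{lem:psi}
For general $(Z,a)\in\cP$, the scheme $\xi(Z,a)$ is a complete intersection $q_1=q_2=q_3=0$ of quadrics, and $F=l_1q_1+l_2q_2+l_3q_3$ for unique linear forms $l_j$. These are independent, and the map
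\[
\psi:\cP\dashrightarrow S,\qquad(Z,a)\mapsto\{l_1=l_2=l_3=0\}
\]
is dominant.
\end{lem}
\begin{proof}
Let $Z$ be general. Then $\gamma_{ij}\ne0$ and, by the previous proof, $\gamma_{ij}\gamma_{jm}\gamma_{mi}\ne\gamma_{ji}\gamma_{mj}\gamma_{im}$ for distinct $i,j,m$. It follows that no row of a non-zero $a\in A_Z$ has two off-diagonal zeros. Choose $a\ne0$ with $a_{12}=0$. By \eqref{eqn:quadrics}, the quadrics through $\xi$ include $x_1x_2$, and their restrictions to $x_1=0$ include $x_3x_4$ and $x_2(a_{24}x_3-a_{23}x_4)$. The plane $x_2=0$ is similar. So the base locus is finite, and $\xi$ is a complete intersection by B\'ezout's theorem. This condition is open. The ideal of $\xi$ is then generated by the $q_j$, which have no linear syzygy. This gives the $l_j$.

If the $l_j$ are dependent, we may write $F=l_1q_1+l_2q_2$. Then $\xi$ lies on a curve in $|H+\ell|$ for a line $\ell\subset S$. Each of these $27$ systems has dimension $4$, and has just one member through a general $Z$, which is smooth. So only finitely many $\xi$ over $Z$ are excluded.

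Finally fix $l=(l_1,l_2,l_3)$. The triples $q$ with $l\cdot q=F$ form an affine space of dimension $11$. Its tangent vectors are the cross products $l\times m$, with $m$ a triple of linear forms. As $S$ is smooth, $l(z_i)\ne0$. Near $z_i$ the triple $q$ is a section of the rank $2$ bundle $l^\perp$ on $S$, with derivative of rank $1$. If $l\times m$ is tangent to the fibre of $\psi$, then $(l\times m)(z_i)$ lies in the image of this derivative. These four conditions are independent, because the values $m(z_i)$ are arbitrary. So the fibres of $\psi$ have dimension at most $7$.
\end{proof}

\section{A Smoothness Criterion for Webs of Quadrics}\label{sec:webs}

\subsection{Seven points}
Write $S$ as the blow-up of $\PP^2$ in six points, represented by $p_1,\dots,p_6\in K^3$. Let $c_1,\dots,c_6\in K^3$ be their Gale transform. This means that $\sum t_ic_i=0$ if and only if $t_i=\lambda(p_i)$ for a linear form $\lambda$. As with the $p_i$, no three of the $c_i$ are collinear and the six do not lie on a conic.

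Consider the $15$ lines through two of the $c_i$ and the $6$ conics through five. Call a further point $c_0$ \emph{ordinary} if it lies on none of these curves, and \emph{special} if it lies on exactly one. Only finitely many points of $\PP^2$ are neither, and we exclude them.

Let $E$ be the generic cubic through $c_0,\dots,c_6$, taken over an algebraically closed extension of $K$. It is smooth. Put $\cL=\cO_E(1)$ and $\cN=\cL^{-1}(c_0+\dots+c_6)$, of degrees $3$ and $4$. We have:
\begin{equation}\label{eqn:norelation}
\parbox{0.85\textwidth}{if $\cL^a\cong\cO_E(\sum n_ic_i)$ with $a>0$, then $c_0$ is special, $n_0>0$, and some $n_j=0$.}
\end{equation}
Indeed, on the blow-up of the seven points, the classes that die on $E$ come from components of reducible anticanonical curves moving in a pencil. For ordinary $c_0$ there are none. For special $c_0$ we get the multiples of the line or conic through $c_0$.

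\subsection{Webs}
A \emph{system} of size $u$ is a tuple $Q=(Q_0,\dots,Q_6)$ of linear maps $U\to W$ between $u$-dimensional spaces, such that $\sum c_i\otimes Q_i=0$. It is \emph{semistable} if $\dim\sum_iQ_i(U')\ge\dim U'$ for all $U'\subseteq U$. Semistable systems form an abelian category of finite length, closed under transposition, whose simple objects are called \emph{stable} \cite{Ki}. A \emph{web} is a system with $W=U^*$ and all $Q_i$ symmetric.

By the residue theorem, for suitable trivializations of the fibres $\cN_{c_i}$, evaluation identifies $H^0(\cN)$ with the space of linear relations among $c_0,\dots,c_6$. So a system gives a map
\[
M:U\otimes\cO_E\to W\otimes\cN,\qquad M(c_i)=Q_i .
\]

\begin{lem}\label{lem:slope}
For a semistable system of size at most $5$, every non-zero subsheaf of $\ker M$ has slope less than $-3/2$.
\end{lem}
\begin{proof}
Otherwise $\ker M$ contains a stable bundle $\cA$ of rank $r$ and degree $-d$, with $0\le d\le3r/2$. Let $U'$ be the smallest subspace with $\cA\subseteq U'\otimes\cO$, and let $u'=\dim U'$. Then $U'^*$ injects into $H^0(\cA^\vee)$, so $u'\le\max(d,1)\le3r/2$. Hence the kernel $\cF$ of $U'^*\otimes\cO\to\cA^\vee$ has rank $u'-r\le u'/3<2$. If $\cF\ne0$ then $u'\ge3$, and $\cF^\vee$ is a non-trivial globally generated line bundle, so $\deg\cF\le-2$. In either case $h^0(\cF\otimes\cN)<u'$. But the transpose of $M$ embeds the dual of $\sum Q_i(U')$ in $H^0(\cF\otimes\cN)$. This contradicts semistability.
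\end{proof}

For $e=(e_0,\dots,e_6)$, let $N(u,e)$ be the scheme of tuples of maps $\phi_i:U\to K^{e_i}$ for which the $Q_i=\phi_i^t\phi_i$ form a web. It is defined by $3u(u+1)/2$ quadratic equations.

\begin{lem}\label{lem:smooth}
Let $u\le5$, and consider the Jacobian matrix of these equations at a point with web $Q$.
\begin{enumerate}
\item[(i)] If $c_0$ is ordinary and $Q$ is semistable, its rows are independent.
\item[(ii)] If $c_0$ is special and $Q$ is stable, its rows satisfy at most one relation. They are independent unless $Q_0\ne0$ and some $Q_j=0$.
\end{enumerate}
\end{lem}
\begin{proof}
A relation among the rows is a symmetric matrix $A$ of linear forms on $\PP^2$ with $\phi_iA(c_i)=0$ for all $i$. Suppose $A\ne0$, and view it as a map $W\otimes\cO_E\to U\otimes\cL$. Both $AM$ and $MA$ vanish at every $c_i$. Let $\vartheta\in H^0(\cL\otimes\cN)$ have divisor $\sum c_i$. With $M_1=M_2=M$ we then have
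\begin{equation}\label{eqn:factor}
AM_1=\vartheta T,\qquad M_2A=\vartheta T'
\end{equation}
for constant matrices $T$, $T'$.

Replace $M_1$ by a minimal subobject on which $A$ is non-zero, and divide by a maximal proper subobject of that. The maps $A$, $T$, $T'$ pass to the quotient. Next replace $M_2$ by the smallest subobject containing the image of $A$, and project to a simple quotient. Now $M_1$, $M_2$ are stable, $A\ne0$, and \eqref{eqn:factor} still holds. Since $M_2T=T'M_1$, the pair $(T,T')$ is zero or an isomorphism.

Suppose it is zero, and let $\cI$ be the image of $A$. Then $\cI\otimes\cL^{-1}\subseteq\ker M_2$ and $\cI^\vee\subseteq\ker M_1^t$. By Lemma~\ref{lem:slope} the slope of $\cI$ is both less than and greater than $3/2$, which is absurd.

So $(T,T')$ is an isomorphism, and $\det A\cdot\det M_1$ is a non-zero multiple of $\vartheta^a$, where $a$ is the size of $M_1$. The divisor of $\det A\in H^0(\cL^a)$ thus has the form $\sum n_ic_i$, and \eqref{eqn:norelation} proves (i).

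In (ii) no replacement is needed, and $A\mapsto T\in K$ is injective. If $A\ne0$, take $j$ with $n_j=0$. Then $A(c_j)$ is invertible, so $Q_j=0$. Also $Q_0\ne0$, since otherwise $\det M$ vanishes to order at least $a$ at $c_0$, giving $n_0=0$.
\end{proof}

\subsection{The moduli space}
Now take $u=5$ and $e=(1,3,3,3,3,3,3)$. The group $G=\GL(U)\times\prod\mathrm{O}(e_i)$ acts on $N=N(5,e)$. Let $\cM(c_0)$ be the Proj of the ring of invariants of $\SL(U)\times\prod\mathrm{O}(e_i)$. By the Hilbert--Mumford criterion (compare \cite{Wa}), it is the good quotient by $G$ of the open set $N^{ss}$ where the web is semistable. Its points are the closed orbits of semistable webs with $\rk Q_i\le e_i$.

Let $\cM^\circ(c_0)$ be the open set of stable webs with $\rk Q_i=e_i$ for all $i$. A stable system has only scalar endomorphisms, so $N^{ss}$ is a $G/\{\pm1\}$-torsor over $\cM^\circ(c_0)$. Rescaling $c_0$ is undone by rescaling $Q_0$. Hence the $\cM(c_0)$ are the fibres of a projective morphism $\cM\to\PP^2$. By Lemma~\ref{lem:smooth} this morphism is smooth along $\cM^\circ(c_0)$, for $c_0$ ordinary or special, of relative dimension $95-45-43=7$.

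\begin{lem}\label{lem:boundary}
The complement of $\cM^\circ(c_0)$ has dimension at most $5$ if $c_0$ is ordinary, and at most $6$ if $c_0$ is special.
\end{lem}
\begin{proof}
Let $(U',W')$ be a stable subobject of a semistable web. Then $(W'^\perp,U'^\perp)$ is also a subobject, and it either meets the first trivially or contains it. In the first case the web is an orthogonal sum. In the second, a one-parameter subgroup degenerates it to
\begin{equation}\label{eqn:hyperbolic}
\begin{pmatrix}0&R^t\\R&0\end{pmatrix}\perp Q',
\end{equation}
with $R$ a stable system and $Q'$ a semistable web. So every point of $\cM(c_0)$ is represented by a web \eqref{eqn:hyperbolic} or by an orthogonal sum of stable webs.

In \eqref{eqn:hyperbolic} we have $R_0=0$ and $\rk R_i\le1$. Thus $R_i=R(p_i)$ for a matrix $R$ of linear forms. If $R$ has size $2$, then $\det R$ vanishes at all the $p_i$ and hence identically. The $R_i$ then have a common kernel or image, contrary to stability. So $R$ is a linear form, which is non-zero at four or more of the $p_i$. For these $i$, and for $i=0$, the ternary form $Q'_i$ is the square of a linear form. The web $Q'$ is determined by $Q'_0$ and three of these $Q_i'$, and the four linear forms span by semistability. So $Q'$ has at most $3$ moduli, and $R$ has at most $2$.

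For ordinary $c_0$, Lemma~\ref{lem:smooth} shows that stable webs of size $u$ with ranks $r_i$ have
\[
d(u,r)=\sum_i\bigl(u+(u-1)+\dots+(u-r_i+1)\bigr)-\frac{5u^2+3u}{2}
\]
moduli. In an orthogonal sum, the ranks at $i$ add up to at most $e_i$. Maximizing separately for each $i$ gives the following bounds for $\sum d$.
\[
\begin{array}{c|ccccccc}
\text{sizes}&5&4,1&3,2&3,1,1&2,2,1&2,1,1,1&1,1,1,1,1\\\hline
\text{bound}&7&8&5&4&2&1&-1
\end{array}
\]
In the first column, a rank less than $e_i$ lowers the bound by at least $3$. In the second, the summand of size $1$ is a linear relation among the $c_i$. It involves either four of $c_1,\dots,c_6$, or $c_0$ and two others. Each index $i\ge1$ involved lowers the bound by $1$, and the index $0$ lowers it by $3$. So in all cases we get at most $5$.

For special $c_0$, at most one summand has $Q_0\ne0$. By Lemma~\ref{lem:smooth}(ii) the bounds increase by at most $1$.
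\end{proof}

\begin{prop}\label{prop:fano}
If $c_0$ is ordinary, every $7$-dimensional component of $\cM(c_0)$ is rationally connected.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:smooth}, $N^{ss}$ is a transversal intersection of $45$ quadrics in an open subset of $\A^{95}$. The residue of the standard volume form is a nowhere vanishing top form $\omega$ on $N^{ss}$. It is homogeneous of degree $95-90=5$, and invariant up to sign under $\SL(U)\times\prod\mathrm{O}(e_i)$. If $g$ is an invariant of degree $10m$, then $\omega^{\otimes2m}/g$ is $G$-invariant. As $G$ is reductive, it descends to a nowhere vanishing pluricanonical form on $\cM^\circ(c_0)\setminus\{g=0\}$. So for sufficiently divisible $m$, the class $-2mK$ is $\cO(10m)$ on $\cM^\circ(c_0)$. The component is normal, so by Lemma~\ref{lem:boundary} the same holds on all of it. Now apply Theorem~\ref{thm:fano}.
\end{proof}

\section{The Fibres of $\psi$}\label{sec:fibres}

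\begin{prop}\label{prop:fibres}
The generic fibre of $\psi$ is rationally connected.
\end{prop}

We first describe $\cP$ in the plane model, with coordinates $y=(y_1,y_2,y_3)$. Consider triples $(D,\theta,b)$ of the following kind. The curve $D$ is a smooth quartic through $p_1,\dots,p_6$, which we identify with its strict transform in $S$. The bundle $\theta$ is a theta characteristic on $D$ with $h^0(\theta)=0$. Finally $b$ is a section of $\theta(2)$, taken up to scalars, with divisor $\sum p_i+Z$, where $Z$ is reduced of degree $4$.

The quartics form an $8$-dimensional family. The bundle $\theta(2)(-\sum p_i)$ has at least two sections, and at most one base point as $D$ is not hyperelliptic. So the triples form a family of dimension at least $9$.

\begin{lem}\label{lem:triples}
There is an irreducible family $\cD$ of triples for which $(D,\theta,b)\mapsto2Z\subset D$ defines a birational map $\cD\dashrightarrow\cP$.
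\end{lem}
\begin{proof}
We have $\cO_D(H-Z)\cong\theta$, so $Z$ is not coplanar. We also have $\cO_D(2H)\cong\omega_D(2Z)$. The residue theorem therefore gives a relation $\sum_idq_{z_i}(v_i)=0$ for all quadrics $q$ through $Z$, where $v_i$ is a non-zero tangent vector to $D$ at $z_i$. This says that the $v_i$ are the rows of a skew matrix $a$. Thus $2Z=\xi(Z,a)$.

The scheme $2Z$ determines $D$. For otherwise a second quartic cuts out $\sum p_i+2Z+Z'$ on $D$, with $Z'$ effective of degree $2$. As $2\sum p_i+2Z\sim5K_D$, we get $2K_D-\sum p_i\sim K_D-Z'$. This class is effective, so the $p_i$ lie on a conic, which is false. Hence $2Z$ determines the triple. A complete intersection $\xi(Z,a)$ determines $a$ up to scalars, so the lemma follows from Lemmas~\ref{lem:jump} and~\ref{lem:psi}.
\end{proof}

Take a general triple in $\cD$. The sheaf $\theta(1)$ is the cokernel of a symmetric $4\times4$ matrix $B$ of linear forms, and $g=\det B$ defines $D$ \cite[\S4]{Be}. Lift $b$ to a column of linear forms, and put
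\[
B'(y_0,y)=\begin{pmatrix}B&b\\b^t&y_0\end{pmatrix},\qquad\det B'=y_0g-\rho .
\]
The quintic $\rho=b^t\operatorname{adj}(B)b$ cuts out $2\sum p_i+2Z$ on $D$. The matrix $B(p_i)$ has rank $3$, and its image contains $b(p_i)$. So there is a unique $t_i$ for which $B'(t_i,p_i)$ has rank $3$. The determinant is singular at this point, that is,
\begin{equation}\label{eqn:gradient}
\nabla\rho(p_i)=t_i\nabla g(p_i).
\end{equation}
Set $c_0=-\sum_{i=1}^6t_ic_i$.

\begin{lem}\label{lem:c0}
The map $\psi$ is the composite of $c_0:\cD\dashrightarrow\PP^2$ and a birational map $\PP^2\dashrightarrow S$.
\end{lem}
\begin{proof}
The $p_i$ do not lie on a conic, so there is a unique triple $w$ of quadratic forms with $w(p_i)=t_ip_i$. Put
\[
l=y\times w,\qquad q=gw-\rho y .
\]
The $l_j$ are cubics through the $p_i$, so they are linear forms on $S$. By \eqref{eqn:gradient} the $q_j$ are sextics singular at the $p_i$, so they are quadratic forms on $S$. Restricting to $D$, we see that the $q_j$ are independent and vanish on $2Z$. They therefore generate its ideal. We have $l\ne0$, since otherwise $w$ is a multiple of $y$ and the $q_j$ vanish on a common curve. Now $l\cdot q=0$ on $S$, and the $q_j$ have no linear syzygy on $\PP^3$. So $l\cdot q$ is a non-zero multiple of $F$, and $\psi$ sends our triple to the point $x=\{l=0\}$.

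The triple $l$ depends linearly on $(t_i)$. It vanishes exactly when $t_i=\lambda(p_i)$ for a linear form $\lambda$, that is, when $c_0=0$. So $l$ is an injective linear function of $c_0$. It remains to see that $x$ determines $l$ up to scalars. Another choice has the form $\sigma l$ with $\sigma\in\GL_3$, and then $y\cdot l=(\sigma^ty)\cdot l=0$. If $\sigma$ were not scalar, $l$ would be proportional to the triple of quadrics $y\times\sigma^ty$. The $l_j$ would then have a common factor, whereas the planes through $x$ cut out no fixed curve. So $\PP^2\dashrightarrow S$ is generically injective, and it is dominant by Lemma~\ref{lem:psi}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fibres}]
Put $Q_0=B'(1,0)$ and $Q_i=B'(t_i,p_i)$. Then $\sum c_i\otimes Q_i=0$, and the ranks are $1,3,\dots,3$. This web is stable, because $y_0g-\rho$ is irreducible. It determines the triple, since $B$ is the restriction of $B'$ to $\ker Q_0$. So $\cD$ is birational over $\PP^2$ to a component of $\cM$. Let $\cM_1$ be the normalization of this component, and let $\cM_1\to\Pi\to\PP^2$ be the Stein factorization.

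Every curve in $\Pi$ is dominated by a divisor of $\cM_1$. By Lemma~\ref{lem:boundary}, a general point of this divisor lies in some $\cM^\circ(c_0)$, where the map to $\PP^2$ is smooth. So $\Pi\to\PP^2$ is unramified in codimension $1$, and by purity it is an isomorphism. The geometric generic fibre of $\cM_1$ is therefore irreducible. We conclude by Proposition~\ref{prop:fano} and Lemma~\ref{lem:c0}.
\end{proof}

\section{A Lifting Criterion}\label{sec:lift}

In this section $K$ is arbitrary and $S(K)\ne\emptyset$. Let $\Lambda$ be a noetherian local $K$-algebra whose residue field $L$ is a regular extension of $K$. Thus $\Pic S_L=\Pic S$. A finite subscheme of $S_L$ \emph{lifts} if it is the closed fibre of a subscheme of $S_\Lambda$ that is finite and flat over $\Lambda$.

\begin{prop}\label{prop:lift}
Let $Z\in\cH(L)$ lie over the generic point of $\cH$. If $Z$ is rationally equivalent on $S_L$ to some $Z_0\in\cH(K)$, then $Z$ lifts.
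\end{prop}

The use of lifting to produce parametrizations is due to Saltman \cite{Sa}. We shall move cycles by residuation, as Coray \cite{Co} does, and by sections of rank $2$ bundles, an idea of Voisin \cite{Vo}.

\subsection{Residuation}
All finite subschemes below are local complete intersections, and $\sqcup$ denotes a disjoint union. If $W$ and $W'$ lift then so does $W\sqcup W'$. Let $\cE$ be a rank $2$ bundle on $S$, defined over $K$. A finite zero scheme of a section of $\cE_L$ lifts, since the section does. Moreover:
\begin{equation}\label{eqn:link}
\parbox{0.85\textwidth}{if $W\sqcup W'$ is such a zero scheme, $W$ lifts, and $H^0(\cE_L)\to H^0(\cE|_W)$ is surjective, then $W'$ lifts.}
\end{equation}
Indeed, we can lift the section so that it vanishes on the lift of $W$. Its zero scheme is finite and flat, and by Nakayama's lemma it contains the lift of $W$ as an open and closed subscheme.

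\begin{lem}\label{lem:subtract}
Suppose that $W\sqcup W'$ and $W'$ lift. Then $W\sqcup P$ lifts, for large $a$ and a general set $P\subset S(K)$ of $h(a-1)$ points.
\end{lem}
\begin{proof}
Let $\cI$ be the ideal sheaf of $W\sqcup W'$ and $\mathfrak m$ its radical. Note that $h(a)-|P|=3a$ is large, and that general points impose independent conditions on a linear system until it is empty. So forms of degree $a$ take arbitrary values simultaneously on $\cO/\mathfrak m\cI$, on $P$, and on the first neighbourhood of any one point of $P$. Hence a general pair $s$ of such forms vanishing on $W\sqcup W'\sqcup P$ generates the ideal of this scheme at each of its points.

The pairs $(P,s)$ form an irreducible variety. It dominates $H^0(\cI(a))^2$, because the zeros of $s$ at $P$ are simple. So the zero scheme of $s$ is finite, say $W\sqcup W'\sqcup P\sqcup W''$. By \eqref{eqn:link}, $W''$ lifts, and hence so does $W'\sqcup W''$.

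The zero scheme is a complete intersection of type $(3,a,a)$ in $\PP^3$, and no non-zero section of $\cO_S(a-1)$ vanishes on $P$. By the Cayley--Bacharach theorem \cite{DGO}, $W'\sqcup W''$ imposes independent conditions in degree $a$. Applying \eqref{eqn:link} again, we see that $W\sqcup P$ lifts.
\end{proof}

Call $W$ \emph{null} if $W\sqcup P$ lifts for some finite $P\subset S(K)$.

\begin{lem}\label{lem:null}
If the cycle of $W$ is rationally equivalent to that of a null scheme, then $W$ is null.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:subtract}, the set $P$ in the definition may be chosen to avoid any finite set. The same lemma then shows that if two of $W$, $W'$, $W\sqcup W'$ are null, so is the third.

Call $V$ a \emph{complement} of $W$ if $W\sqcup V$ is null. Using two general forms of large degree through $W$, we find complements avoiding any finite set. Suppose that $W\sqcup V$, $W'\sqcup V$, $W\sqcup V'$ are null and $W'\cap V'=\emptyset$. Then $W'\sqcup V'$ is null. This is clear if the four schemes are pairwise disjoint. The general case follows by passing through a complement of $V$ and a complement of $W$ that avoid everything else. So having a common complement is an equivalence relation, and the classes $[W]$ form an abelian group under disjoint union. Its zero element consists of the null schemes.

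We claim that $[W]=\sum m_p[p]$, where $\sum m_pp$ is the cycle of $W$. For coprime $a,b$ in the local ring $\cO_p$, let $\langle a,b\rangle$ be the class of $\Spec\cO_p/(a,b)$. Then
\[
\langle a,b_1b_2\rangle=\langle a,b_1\rangle+\langle a,b_2\rangle .
\]
To see this, replace $a,b_1,b_2$ by forms that approximate them to high order at $p$ and are otherwise general. The three global intersections are null, and away from $p$ the first is the disjoint union of the other two.

Now let $a,b$ be non-units, and choose parameters $x,y$ at $p$ with $y\nmid ab$. As $\cO_p/y$ is a discrete valuation ring, we may suppose that $b=ca+yb'$. Then $\langle a,b\rangle=\langle a,y\rangle+\langle a,b'\rangle$, and $\langle a,y\rangle=\langle x^m,y\rangle=m[p]$ for some $m\ge1$. Lengths obey the same rules, so the claim follows by induction on the length.

Thus $[W]$ is the value on the cycle of $W$ of a homomorphism defined on all zero-cycles. Rational equivalence is generated by differences of cycles cut on an integral curve by two forms of the same degree. Each of these is the cycle of a zero scheme of a sum of two line bundles defined over $K$. So the homomorphism kills it.
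\end{proof}

\subsection{Removing the extra points}
Fix $o\in S(K)$, and let $\cF$ be the kernel of the surjection $\cO(1)^3\to\cI_o(2)$ given by the three linear forms through $o$. This is a rank $2$ bundle with $c_1=H$, $c_2=2$ and $H^1(\cF)=0$. It is generated by its sections away from $o$, and a general section vanishes just at the two residual points of a line through $o$. Its restriction to a smooth plane section missing $o$ is stable. For that restriction is globally generated and its dual has no sections, so its quotient line bundles have degree at least $2$.

\begin{lem}\label{lem:horace}
Let $a\ge2$, and let $(\cE,\nu,m)$ be one of
\[
\bigl(\cO(a)^2,\ 3a^2,\ h(a)-2\bigr),\qquad\bigl(\cF(a),\ 2h(a),\ h(a)+a\bigr).
\]
A general section of $\cE$ has $\nu$ simple zeros. Any $m$ of them form a general set $P$ of $m$ points, and $H^1(\cE\otimes\cI_P)=0$.
\end{lem}
\begin{proof}
We have $c_2(\cE)=\nu$. We first find a set $P$ of $m$ points with $H^1(\cE\otimes\cI_P)=0$, and a section vanishing on $P$ with a simple zero at one point of $P$. Start with $\cO(1)^2$ and two general points, or with $\cF$ and one. To pass from $\cE(-1)$ to $\cE$, multiply the section by the equation of a general plane section $E$. Add a set $P'$ of $3a$, respectively $3a+1$, general points of $E$. The bundle $\cE|_E(-P')$ is a sum of non-trivial line bundles of degree $0$, respectively stable of degree $1$. So its $H^1$ vanishes, and the restriction sequence completes the induction.

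Consider the pairs consisting of an ordered set $P$ with $H^1(\cE\otimes\cI_P)=0$ and a section vanishing on $P$. They form an irreducible variety. By symmetry, for a general pair all points of $P$ are simple zeros. So this variety dominates $H^0(\cE)$.

It remains to see that the monodromy group of the zeros is the full symmetric group. Now $\cE(-2)$ is generated by its sections on $S\setminus\{o\}$. So on this set the sections of $\cE$ separate pairs of points and generate $2$-jets, and those vanishing doubly at one point generate $\cE$ at all others. The first property gives double transitivity. The others give a section with exactly one double zero and no other multiple zero, and hence a transposition.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lift}]
By Lemmas~\ref{lem:null} and~\ref{lem:subtract}, $Z\sqcup P$ lifts for a general set $P\subset S(K)$ of suitable size. We remove the points of $P$ one at a time. So let $W\sqcup\{p\}$ be general of degree $d+1\ge5$, with $p\in S(K)$, and suppose that it lifts.

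Choose $\cE$ in Lemma~\ref{lem:horace} with $d+1\le m$ and $\nu-d\le m$. The first bundle serves for $h(a-1)\le d\le h(a)-3$, and the second for $d=h(a)-2$ and $d=h(a)-1$. Since $h(1)=4$, this covers all $d\ge4$. A general section through $W\sqcup\{p\}$ has zero scheme $W\sqcup\{p\}\sqcup W'$. By \eqref{eqn:link}, $W'$ lifts. So $W'\sqcup\{p\}$ lifts, and by \eqref{eqn:link} again $W$ lifts.
\end{proof}

\section{Mordell--Weil Generation}\label{sec:MW}

In this section $X$ is defined over $k$ and $n\ge2$. Let $Y$ be a smooth projective variety with $Y(k)\ne\emptyset$, let $Y^\circ\subseteq Y$ be dense and open, and let $f:Y^\circ\to X$ be dominant with rationally connected generic fibre. A \emph{step} replaces $x\in X(k)$ by $x\circ f(y)$, where $y\in Y^\circ(k)$ and $(x,f(y))\in\cG$. Steps are reversible.

\begin{prop}\label{prop:MW}
Assume \textup{(CT)}. There is a finite set $\cS\subset X(k)$ such that every other point of $X(k)$ is reached from a point of $\cS$ in eight steps.
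\end{prop}

We may shrink $Y^\circ$ so that $f$ is smooth and its non-empty fibres are rationally connected. Let $\cW\subset X\times Y^\circ\times Y^\circ$ be the open set of $(x,y_1,y_2)$ for which
\[
w=x\circ f(y_1),\qquad u=w\circ f(y_2)
\]
are defined. Write $\cW_x\subset Y^2$ for its fibre over $x$, and $\cW_{x,u}$ for its fibre over $(x,u)$.

\begin{lem}\label{lem:chains}
The morphism $(x,u):\cW\to X^2$ is smooth and surjective, with rationally connected fibres. For each $x$, every prime divisor of $Y^2$ outside $\cW_x$ dominates $X$ under $u$.
\end{lem}
\begin{proof}
Via $(x,w,u)$, the variety $\cW$ is the pull-back of $f\times f$ to an open subset of $X^3$. This open set contains $(x,w,u)$ for every pair $(x,u)$ and general $w$. The first claim follows.

On a divisor $\Delta\times Y$ or $Y\times\Delta$, one of the points $w$, $f(y_2)$ is generic over the field of definition of the other. So $u$ is generic. Any other divisor outside $\cW_x$ dominates, under $(w,f(y_2))$, a divisor of $X^2\setminus\cG$. Such a divisor dominates both factors. Its general pair spans a line that is tangent to $X$ at one of the two points and is not contained in $X$, since the lines on $X$ form a family of dimension $2n-4$. So there $u$ equals $w$ or $f(y_2)$, and is again generic.
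\end{proof}

Let $\cW'\to X^2$ be the family with fibres $\cW'_{x,x'}=\cW_x\times_X\cW_{x'}$, the product being taken over $u$. It too is smooth with rationally connected fibres. A $k$-point of $\cW'_{x,x'}$ joins $x$ to $x'$ in four steps.

Over a dense open $\Omega\subseteq X^2$, we embed $\cW$ and $\cW'$ as fibrewise dense open subsets of smooth projective families $V$ and $V'$. Let $N$ exceed the bound of Lemma~\ref{lem:brauer}(i) for $V$, and let $\Theta$ be the thin set of Lemma~\ref{lem:brauer}(ii) for $V'$. The next lemma does not use (CT).

\begin{lem}\label{lem:pigeon}
Let $x_1,\dots,x_N,u\in X(k)$ be distinct, with $(x_i,u)\in\Omega$ for all $i$ and $(x_i,x_j)\in\Omega(k)\setminus\Theta$ for $i<j$. Let $P_i\in\prod_v\cW_{x_i,u}(k_v)$, and suppose that each $P_i$, viewed as an adelic point of $Y^2$, is orthogonal to $\Br Y^2$. Then for some $i<j$ the adelic point $(P_i,P_j)$ of $V'_{x_i,x_j}$ is orthogonal to $\Br V'_{x_i,x_j}$.
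\end{lem}
\begin{proof}
By Bertini's theorem there is a smooth geometrically integral curve $C\subset X$ through all the $x_i$. Let $\Lambda$ be its semi-local ring at these points, and let $V_\Lambda$ be the restriction of $V$ to $\Spec\Lambda\times\{u\}$. The group $\Br V_\Lambda/\Br\Lambda$ injects into $\Br V_{k(C)}/\Br k(C)$, so it has order less than $N$. Each $P_i$ defines a character of this group by the Brauer--Manin pairing. Choose $i<j$ such that $P_i$ and $P_j$ define the same character.

Let $\beta_0\in\Br V'_{x_i,x_j}$. By Lemma~\ref{lem:brauer}(ii), applied to $\{x_i\}\times C$, it is the specialization of a class $\beta$ that is unramified over $k(C)$. We use two smooth $\Lambda$-models of the function field on which $\beta$ lives. The first is $\cU=\cW_{x_i}\times_X\cW_\Lambda$. The second, $\cV$, is the smooth projective family with fibres $V_{x_i,u'}\times V_{c,u'}$, over the open set of $(c,u')\in\Spec\Lambda\times X$ where both factors are defined.

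Consider the residue of $\beta$ along the fibre $c=x_l$. It is an \'etale class on this fibre in both models. The fibres of $\cV$ over $(x_l,u')$ are geometrically simply connected, so the residue comes from $k(X)$. As $\cU_{x_l}\to X$ is smooth and surjective, it is unramified on $X$. As $X$ is geometrically simply connected, it is constant. So after subtracting a class in $\Br k(C)$, which changes $\beta_0$ by a constant, we may suppose that $\beta$ lies in both $\Br\cU$ and $\Br\cV$.

Restrict $\beta$ to the locus $u'=u$ in $\cV$, which is $V_{x_i,u}\times V_\Lambda$. By Lemma~\ref{lem:brauer}(iii) it becomes $b_1+b_2$, with $b_1\in\Br V_{x_i,u}$ and $b_2\in\Br V_{k(C)}$. The class $b_2$ has no residues along the closed fibres, so it lies in $\Br V_\Lambda$. By the choice of $i$ and $j$,
\[
\langle\beta_0,(P_i,P_j)\rangle=\langle b_1,P_i\rangle+\langle b_2,P_j\rangle=\langle b_1,P_i\rangle+\langle b_2,P_i\rangle=\langle\delta,P_i\rangle,
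\]
where $\delta\in\Br\cW_{x_i}$ is the restriction of $\beta$ to the diagonal of $\cU_{x_i}=\cW_{x_i}\times_X\cW_{x_i}$.

The model $\cV$ shows that $\delta$ is unramified over $k(X)$. By Lemma~\ref{lem:chains} it is then unramified along every divisor of $Y^2$. Hence $\delta\in\Br Y^2$, and $\langle\delta,P_i\rangle=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:MW}]
Otherwise there is an infinite sequence $z_1,z_2,\dots$ in $X(k)$, no two terms of which are joined in eight steps.

The variety $Y$ is rationally connected. So $\Br Y^2/\Br k$ is finite, and $Y(k)$ is Zariski dense by (CT). Choose a finite set $\Sigma$ of places such that, for $v\notin\Sigma$,
\begin{enumerate}
\item[(a)] every class in $\Br Y^2$ is constant on $Y^2(k_v)$;
\item[(b)] $\cW_{x,u}(k_v)\ne\emptyset$ for all $x,u\in X(k_v)$.
\end{enumerate}
For (b), spread out the first part of Lemma~\ref{lem:chains} over a projective model of $X^2$, and apply the Lang--Weil estimates and Hensel's lemma.

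Put $k_\Sigma=\prod_{v\in\Sigma}k_v$. Passing to a subsequence, we suppose that $z_i$ converges to $z_\infty\in X(k_\Sigma)$. Choose $\eta,\eta'\in Y^2(k)$ so general that two steps along $\eta$ take $z_\infty$ to a point $x_\infty$, and two steps along $\eta'$ take $x_\infty$ to a point $u_\infty$. Let $U$ be a neighbourhood of $\eta'$ in $Y^2(k_\Sigma)$ on which all classes of $\Br Y^2$ are constant. By smoothness, $\cW_{x,u}(k_\Sigma)$ meets $U$ for all $(x,u)$ near $(x_\infty,u_\infty)$. Discarding initial terms, we suppose that all the $z_i$ are near $z_\infty$.

Given $(\eta_1,\dots,\eta_N,\eta'')\in(Y^2)^{N+1}$, let $x_i$ be obtained from $z_i$ along $\eta_i$, and let $u$ be obtained from $x_1$ along $\eta''$. The resulting rational map to $X^{N+1}$ is dominant, with geometrically integral generic fibre. So the conditions on $x_i$ and $u$ in Lemma~\ref{lem:pigeon} hold outside a thin set of parameters. A thin set can be avoided by imposing open conditions at finitely many places outside any given finite set \cite[\S\S3.5--3.6]{Se}. By (CT), we can therefore satisfy these conditions with a $k$-point close to $(\eta,\dots,\eta,\eta')$ at the places of $\Sigma$.

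Now choose $P_i\in\prod_v\cW_{x_i,u}(k_v)$ with $\Sigma$-component in $U$. It pairs with $\Br Y^2$ as the rational point $\eta'$ does, that is, trivially. By Lemma~\ref{lem:pigeon} and (CT), some $V'_{x_i,x_j}$ has a Zariski dense set of $k$-points. So $x_i$ and $x_j$ are joined in four steps, and $z_i$ and $z_j$ in eight. This is a contradiction.
\end{proof}

\section{Proofs of the Theorems}

\begin{proof}[Proof of Theorem~\ref{thm:geom}]
Suppose first that $X=S$ is a surface. Choose $Z_0\in\cH_0(K)$. The norm of $\cT$ along the universal quadruple is a $T$-torsor over $\cH_0$. Twist it so that it is trivial at $Z_0$, and let $Y_1$ be its pull-back to $\cP$. This is a smooth geometrically integral variety with a $K$-point. Let $Y$ be a smooth compactification, and let $f$ be the composite of $Y_1\to\cP$ and $\psi$. The generic fibre of $f$ is a $T$-torsor over that of $\psi$. So (i) follows from Proposition~\ref{prop:fibres}.

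Embed an affine open subset of $Y$ in $\A^N$, and let $\Lambda$ be the local ring of $\A^N$ at its generic point. The residue field is $L=K(Y)$. Let $(Z,a)\in\cP(L)$ be the image of the generic point of $Y$. By construction $Z-Z_0$ has trivial class in $H^1(L,T)$. So $Z$ is rationally equivalent to $Z_0$ by Theorem~\ref{thm:chow}, and $Z$ lifts to $\cH_0(\Lambda)$ by Proposition~\ref{prop:lift}. As $\cP$ is the projectivization of a vector bundle, $(Z,a)$ lifts to $\cP(\Lambda)$. Composing with $\psi$ gives a rational map $\A^N\dashrightarrow S$, which is defined at the generic point of $Y$ and restricts there to $f$. This proves (ii).

For $n\ge3$, let $\Gamma$ be the Grassmannian of $3$-planes through a fixed point of $X(K)$. The generic such plane cuts out a smooth cubic surface over $K(\Gamma)$ with a rational point. Apply the first case to it, and spread out over an open subset of $\Gamma$. We get a map to the incidence variety $\{(\Pi,x):x\in X\cap\Pi\}$, with rationally connected generic fibre, and we compose it with the projection to $X$. The generic fibre of this projection is a Grassmannian, so (i) holds. Since $\Gamma$ is rational, (ii) holds and there is a smooth $K$-point.
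\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may suppose $X(k)\ne\emptyset$. Take $f$ as in Theorem~\ref{thm:geom}, factoring through $\varphi:\A^N\dashrightarrow X$, and take $\cS$ as in Proposition~\ref{prop:MW}. Every point of $X(k)$ is then a value of one of the constant maps $s\in\cS$, or of one of the maps
\[
(\A^N)^8\dashrightarrow X,\qquad(t_1,\dots,t_8)\mapsto\bigl(\cdots(s\circ\varphi(t_1))\circ\cdots\bigr)\circ\varphi(t_8)\qquad(s\in\cS).
\]
Restricting to lines, we see that any two values of the same map are $R$-equivalent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:span}]
Again suppose $X(k)\ne\emptyset$. We use the tangent sections $X_B=X\cap T_BX$ as in \cite{PS}. They are geometrically integral with finite singular locus, and only finitely many of them are cones with vertex $B$ \cite[\S\S4--5]{PS}. For any other $B\in X(k)$, projection from $B$ shows that $X_B$ is $k$-rational. Fix such a point $B$.

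Let $Y^\circ$ be the variety of pairs $(C,D)$ such that $C$ is a smooth point of $X_B$, $D$ is a smooth point of $X_C$, and neither of the lines $BC$, $CD$ lies in $X$. It is smooth and geometrically integral, and it has $k$-points. Put $f(C,D)=D$. Then $f(Y^\circ(k))\subseteq\spn(B)$.

For general $D$, the fibre of $f$ is open in the variety
\[
F(C)=0,\qquad\nabla F(C)\cdot D=0,\qquad\nabla F(B)\cdot C=0
\]
considered in \cite{PS}. The divisor $\{D\in X_C\}$ of $X_B\times X$ is singular only where $C$ is singular on $X_B$ or $D$ is singular on $X_C$. This locus does not dominate $X$. So for general $D$ the variety above is a smooth complete intersection of type $(2,3)$ in $\PP^n$. For $n\ge5$ it is Fano, and so rationally connected. Proposition~\ref{prop:MW} now gives $X(k)=\spn(\cS\cup\{B\})$.
\end{proof}

\end{document}
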